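\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\bR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\tM{\tilde M}
\def\tN{\tilde N}
\def\tA{\tilde{\mathcal A}}
\def\tchi{\tilde\chi}
\def\eps{\varepsilon}
\def\Wss{W^{\rm ss}}
\def\Wuu{W^{\rm uu}}
\def\Es{E^{\rm s}}
\def\Eu{E^{\rm u}}
\def\Ecs{E^{\rm cs}}

\newtheorem{thmy}{Theorem}
\renewcommand{\thethmy}{\Alph{thmy}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\title[The marked length spectrum detects Anosov flows]{The marked length spectrum detects Anosov geodesic flows}
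\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that two closed Riemannian manifolds of the same dimension have the same marked length spectrum and that one of them has Anosov geodesic flow. We prove that so does the other, about which nothing is assumed. It follows that an Anosov surface is determined by its marked length spectrum among all Riemannian surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

How much of a Riemannian metric can be read off from the lengths of its closed geodesics is a classical question in geometry and dynamics. The best known form of it is the conjecture of Burns and Katok~\cite{BK} that a closed manifold of negative curvature is determined by its marked length spectrum.

\begin{definition}
For a closed Riemannian manifold $(M,g)$ and $\beta\in\pi_1(M)$, let $\ell_g(\beta)$ be the least length of a loop freely homotopic to $\beta$. Two closed manifolds $(M,g)$ and $(N,g_0)$ have the \emph{same marked length spectrum} if some isomorphism $\pi_1(M)\to\pi_1(N)$ carries $\ell_g$ to $\ell_{g_0}$. A metric is \emph{Anosov} if its geodesic flow is an Anosov flow.
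\end{definition}

For surfaces the conjecture was proved by Otal~\cite{Ot} and Croke~\cite{Cr}. Croke, Fathi, and Feldman~\cite{CFF} allowed $g_0$ to have nonpositive curvature and $g$ to be any metric without conjugate points. Guillarmou, Lefeuvre, and Paternain~\cite{GLP} treated the case of two Anosov surfaces. In higher dimension, Katok~\cite{Ka} dealt with two conformally equivalent negatively curved metrics. Hamenst\"adt~\cite{Ha}, using the work of Besson, Courtois, and Gallot~\cite{BCG}, dealt with $g$ negatively curved and $g_0$ locally symmetric. Guillarmou and Lefeuvre~\cite{GL} proved a local version.

In these theorems the second metric $g$ is known in advance to be Anosov, or at least to have no conjugate points. There is a reason for this. The marked length spectrum records only minimizing geodesics, and for a general metric these occupy a small part of the unit tangent bundle. For an arbitrary metric $g$, the closest result in the literature that we know of is the recent theorem of Cossarini and Sabourau~\cite{CS}: on a surface, if $g_0$ is Anosov and $\ell_g\ge\ell_{g_0}$, then the area of $g$ is at least that of $g_0$. This leaves the problem whether the hypothesis on $g$ is needed at all. \emph{Can a metric with conjugate points, or one whose geodesic flow is only nonuniformly hyperbolic, have the marked length spectrum of an Anosov metric?}

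Our starting point is the work of Gelfert and Ruggiero~\cite{GR}. A \emph{time-preserving semi-conjugacy} from a flow $\phi_t$ to a flow $\psi_t$ is a continuous surjection $\chi$ with
\[
	\chi\circ\phi_t=\psi_t\circ\chi\quad\text{for all }t\in\bR .
\]
It is a \emph{time-preserving conjugacy} if it is a homeomorphism. For higher genus surfaces without focal points, Gelfert and Ruggiero collapsed each strip of bi-asymptotic geodesics to a single orbit. They obtained a time-preserving semi-conjugacy onto an expansive model flow, and used it to carry the uniqueness of the measure of maximal entropy from the model back to the geodesic flow. Mamani and Ruggiero~\cite{MR} extended the construction to visibility manifolds. We run this scheme in a situation where the model is prescribed, namely the geodesic flow of $g_0$, and we carry back hyperbolicity itself.

\begin{thmy}\label{main}
Let $(M,g)$ and $(N,g_0)$ be $C^\infty$ closed connected Riemannian manifolds of the same dimension $n\ge2$ and with the same marked length spectrum. Suppose that $g_0$ is Anosov.

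Then $g$ is Anosov, and in particular has no conjugate points. The two geodesic flows are related by a time-preserving conjugacy which sends Liouville measure to Liouville measure, and $\Vol(M,g)=\Vol(N,g_0)$.
\end{thmy}

There is no hypothesis on $g$, and $M$ is not assumed to be aspherical. The hypothesis on the dimension is necessary, as $M=N\times S^2$ shows. We know of no earlier proof of Theorem~\ref{main} for a general Anosov metric $g_0$, even if $n=2$ and $g$ is assumed to have no conjugate points. For the equality of volumes under regularity or pinching hypotheses, see~\cite{CK,Ha,GRH}.

Theorem~\ref{main} does not settle the Burns--Katok conjecture in higher dimension. It shows that rigidity among Anosov metrics and rigidity among all metrics are the same problem. Combining it with~\cite{GLP} and with the argument of~\cite{Ka}, we get the following.

\begin{thmy}\label{rigidity}
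Let $g_0$ be an Anosov metric on a closed connected manifold $N$ and let $g$ be any $C^\infty$ Riemannian metric on $N$ with $\ell_g=\ell_{g_0}$.
\begin{enumerate}
\item[(i)] If $N$ is a surface, then $g$ and $g_0$ are isometric by a map homotopic to the identity.
\item[(ii)] If $g$ is conformal to $g_0$, then $g=g_0$.
\end{enumerate}
\end{thmy}

Uniform hyperbolicity is a property of the derivative, and for general smooth systems it is not preserved by topological conjugacy. For geodesic flows it is.

\begin{thmy}\label{conjugacy}
If the geodesic flow of a $C^\infty$ closed connected Riemannian manifold is time-preserving conjugate to an Anosov geodesic flow, then it is Anosov.
\end{thmy}

The proof of Theorem~\ref{main} goes as follows. We first collapse strips inside a compact set $\cA$ of minimizing geodesics of $g$, obtaining a time-preserving semi-conjugacy $\chi$ from $\cA$ onto the flow of $g_0$. The triangle inequality imposes a constraint on pairs of points in the graph of $\chi$ (Section~\ref{sec:semi}). This constraint forces the graph to be rectifiable, with the two contact forms agreeing on it, so that $\cA$ has positive volume (Section~\ref{sec:graph}). Pesin theory and invariance of domain then show that $\cA$ is the whole unit tangent bundle (Section~\ref{sec:ncp}). Next we compare the Lyapunov exponents of the two flows for every invariant measure (Section~\ref{sec:strips}). Finally, the finite area of the graph produces short periodic orbits near every point, and these make the estimates uniform (Section~\ref{sec:uniform}).

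\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Standing assumption.}
Until the last subsection, $(M,g)$ and $(N,g_0)$ are as in Theorem~\ref{main}. We identify both fundamental groups with a group $\Gamma$ so that $\ell_g=\ell_{g_0}=:\ell$, and we put $k:=n-1$.
\medskip

Let $\tM$, $\tN$ be the universal coverings and $d$, $d_0$ their distances. The geodesic flows of $g$ and $g_0$, downstairs or upstairs, are $\phi_t$ and $\psi_t$. We write $\pi$ for footpoint projections, $\gamma_v$ for the geodesic with initial velocity $v$, and $d_S$ for Sasaki distances. The flows are the Reeb flows of the canonical contact forms $\alpha$ and $\alpha_0$. The Liouville measures
\[
	m:=\lvert\alpha\wedge d\alpha^k\rvert,\qquad m_0:=\lvert\alpha_0\wedge d\alpha_0^k\rvert
\]
are not normalized. Their total masses are $\Vol(M,g)$ and $\Vol(N,g_0)$ times one constant depending on $n$. The letters $C$ and $c$ denote positive constants which may change from line to line.

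\subsection{Anosov geodesic flows}

The Busemann function of $w\in T_1\tN$ is
\[
	b_w(y):=\lim_{t\to\infty}\big(d_0(y,\gamma_w(t))-t\big).
\]
It is $1$-Lipschitz and satisfies $b_{\psi_tw}=b_w+t$. Moreover, $b_{-w}+b_w\ge0$, with equality along $\gamma_w$. The following facts are classical, see~\cite{Kl,Eb,Ru,Kn}.

\begin{theorem}\label{geometry}
\begin{enumerate}
\item[(i)] The metric $g_0$ has no conjugate points and $\tN$ is Gromov hyperbolic. Let $\partial$ be its boundary and $w^\pm\in\partial$ the endpoints of $\gamma_w$. The map $w\mapsto w^+$ is a homeomorphism from each unit tangent sphere onto $\partial$. Two distinct points of $\partial$ are joined by exactly one geodesic, which depends continuously on them.
\item[(ii)] The function $b_w$ depends continuously on $w$. The difference $b_w-b_{w'}$ is constant if, and only if, $w^+=w'^+$; we call $w^+$ the \emph{center} of $b_w$. The strong stable and unstable manifolds in $T_1\tN$ are the properly embedded submanifolds
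\[
	\Wss(w)=\{w'\colon b_{w'}=b_w\},\qquad \Wuu(w)=\{w'\colon b_{-w'}=b_{-w}\}.
\]
\item[(iii)] There is $\lambda>0$ such that if two geodesics $c_1,c_2$ of $\tN$ both pass within distance $R$ of each of two points at distance $T$, then $\dist(c_1,c_2)\le C(R)e^{-\lambda T}$.
\end{enumerate}
\end{theorem}

Let $B_T(w,r):=\{w'\colon d_S(\psi_tw,\psi_tw')\le r\text{ for }0\le t\le T\}$ be the Bowen ball, and let
\[
	J(w,T):=\log\big\lvert\det D\psi_T|_{\Eu(w)}\big\rvert .
\]
This is a continuous additive cocycle. We shall use specification and the volume lemma, see~\cite{Bo,BR,FH}.

\begin{theorem}\label{dynamics}
\begin{enumerate}
\item[(i)] For every $\eps>0$ there is $\tau$ such that each orbit segment of length $T$ in $T_1N$ is $\eps$-shadowed by a periodic orbit with a period in $[T,T+\tau]$. Every ball of radius $r\le1/2$ in $T_1N$ contains a periodic point of period at most $C\lvert\log r\rvert$.
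\item[(ii)] For every small $r>0$, all $w$, and all $T\ge0$,
\[
	c(r)\,e^{-J(w,T)}\le m_0(B_T(w,r))\le C(r)\,e^{-J(w,T)}.
\]
The analogous estimate holds along a hyperbolic closed orbit of any smooth flow.
\end{enumerate}
\end{theorem}

The second assertion of (i) follows from the first, since shadowing is exponentially accurate in the middle of the segment. The lower bound in (ii) also holds for the connected component $Y_T(w,r)$ of $w$ in $B_T(w,r)$. Indeed, by the local product structure, each point of $B_T(w,r/C)$ is joined to $w$ inside $B_T(w,r)$ by a stable arc, a flow arc, and an unstable arc.

\subsection{Lines and axes}

Since $\tN$ is contractible, there is a continuous $\Gamma$-equivariant map $f\colon\tM\to\tN$. It is a quasi-isometry. Hence $\tM$ is Gromov hyperbolic, and $f$ identifies its boundary with $\partial$. The group $\Gamma$ acts minimally on $\partial$. We refer to~\cite{BH} for coarse hyperbolic geometry.

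A \emph{line} is a geodesic $\bR\to\tM$ which minimizes between any two of its points. The vectors $v$ tangent to lines form a closed set, on which the endpoints $v^\pm\in\partial$ are continuous. For $\beta\ne1$, a shortest closed geodesic in the class of $\beta$ lifts to a geodesic which $\beta$ translates by $\ell(\beta)$. We call it an \emph{axis} of $\beta$. Since $g_0$ has no conjugate points, we have $\ell(\beta^j)=j\,\ell(\beta)$ for $j\ge1$. So axes in $\tM$ are lines, and they have the same endpoints as the axis of $\beta$ in $\tN$. The next lemma is well known, compare~\cite{Fu}.

\begin{lemma}\label{rough}
We have $\lvert d(x,x')-d_0(fx,fx')\rvert\le C$ for all $x,x'\in\tM$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{dynamics}(i) to the segment from $fx$ to $fx'$. We get $\beta\in\Gamma$ whose axis in $\tN$ passes within $C$ of $fx$, with $d_0(\beta fx,fx')\le C$ and $\lvert\ell(\beta)-d_0(fx,fx')\rvert\le C$. Then $d(\beta x,x')\le C$. By the Morse lemma, an axis of $\beta$ in $\tM$ passes within $C$ of $x$. Therefore $\lvert d(x,\beta x)-\ell(\beta)\rvert\le C$.
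\end{proof}

\subsection{Stable manifolds}

The contact planes $\cC_v:=\ker\alpha_v$ form an invariant symplectic bundle of rank $2k$. By the Lyapunov exponents of $\phi_t$ we mean those on $\cC$. They are symmetric about $0$. We need the following part of Pesin theory, see~\cite[Chapters 7--9]{BP} and~\cite[Corollary 6.1.4]{LY}.

\begin{theorem}\label{pesin}
Let $\mu$ be a finite $\phi_t$-invariant measure on $T_1M$.
\begin{enumerate}
\item[(i)] For $\mu$-almost every $v$ there is an embedded $C^1$ disc $W^{\rm s}_{\rm loc}(v)$ centered at $v$, depending measurably on $v$, and tangent at $v$ to the sum $\Es(v)$ of the Oseledets spaces with negative exponent. The forward orbits of its points stay close to that of $v$, and their distance to it tends to zero. The same holds for negative time.
\item[(ii)] If $\mu=m$ and $m(Z)=0$, then for almost every $v$ with $\Es(v)\neq0$ the set $Z$ has zero volume in $W^{\rm s}_{\rm loc}(v)$.
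\end{enumerate}
\end{theorem}

\section{The semi-conjugacy to the model flow}\label{sec:semi}

In this section we collapse strips of lines. Unlike in~\cite{GR}, the geodesics of $g$ are not yet known to form horospherical foliations. We replace these by a family of Lipschitz functions on $\tM$ built from the Busemann functions of $\tN$.

Let $\cH:=\{b_w\colon w\in T_1\tN\}$, with the topology of locally uniform convergence. It is invariant under $\Gamma$ and under adding constants. The subset $\cH_o$ of functions vanishing at a base point $o$ is compact. Put
\[
	\langle b,b'\rangle:=\inf_{\tN}\,(b+b'),\qquad b,b'\in\cH.
\]
If the centers are distinct, this is the value of $b+b'$ at any point of the geodesic joining them, and it is continuous there. If the centers agree, it is $-\infty$. Being an infimum, it is upper semicontinuous. Hence it is continuous as a map into $[-\infty,\infty)$. For $w,w'\in T_1\tN$ and $v,v'\in T_1\tM$ define
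\[
	S(w,w'):=\langle b_{-w},b_{w'}\rangle,\qquad
	h(v,v'):=d\big(\gamma_v(-1),\gamma_{v'}(1)\big)-2 .
\]
Each measures the cost of passing from the past of the first vector to the future of the second. If $w^-\ne w'^+$ and $y\in\Wuu(w)$ is the vector with $y^+=w'^+$, then
\begin{equation}\label{eq:S}
	b_{w'}=b_y+S(w,w'),\quad\text{that is,}\quad \psi_{S(w,w')}\,y\in\Wss(w').
\end{equation}

Here is what we prove in this section.

\begin{theorem}\label{semi}
There are a closed set $\tA\subset T_1\tM$ of vectors tangent to lines, invariant under $\Gamma$ and $\phi_t$, and a continuous equivariant map $\tchi\colon\tA\to T_1\tN$ with the following properties. Let $\chi\colon\cA\to T_1N$ be the induced map on $\cA:=\tA/\Gamma$.
\begin{enumerate}
\item[(i)] We have $\tchi\circ\phi_t=\psi_t\circ\tchi$, $(\tchi v)^\pm=v^\pm$, and $d_0(f\pi v,\pi\tchi v)\le C$.
\item[(ii)] The map $\chi$ is onto. If $\psi_Pw=w$ with $P>0$, then some $v\in\chi^{-1}(w)$ satisfies $\phi_Pv=v$.
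\item[(iii)] If $v,v'\in\tA$ satisfy $\pi v=\pi v'$ and $v^+=v'^+$, then $v=v'$.
\item[(iv)] For all $v,v'\in\tA$ we have $S(\tchi v,\tchi v')\le h(v,v')$.
\end{enumerate}
\end{theorem}

The construction borrows calibrated curves from weak KAM theory~\cite{Fa} and the $c$-transform from optimal transport. For a related use of antipodal functions on the boundary, see~\cite{Bi}.

\begin{lemma}\label{potential}
There is a continuous $\Gamma$-invariant function $\Phi\colon\tM\times\cH\to\bR$ which is $1$-Lipschitz in the first variable and satisfies $\Phi(x,b+s)=\Phi(x,b)+s$ for $s\in\bR$.
\end{lemma}

\begin{proof}
Let $\Phi_0(x,b):=\inf_{z\in\tM}\big(d(x,z)+b(fz)\big)$. By Lemma~\ref{rough},
\[
	b(fx)-C\le\Phi_0(x,b)\le b(fx).
\]
This function has all the required properties, except possibly continuity in $b$. Define
\[
	\Phi(x,b):=\sup_{b'\in\cH}\big(\langle b,b'\rangle-\Phi_0(x,b')\big).
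\]
From $\langle b,b'\rangle\le b(fx)+b'(fx)$ we get $\Phi(x,b)\le b(fx)+C$. Choosing $b'$ so that the geodesic joining the two centers passes through $fx$, we get $\Phi(x,b)\ge b(fx)$. So $\Phi$ is finite, and it inherits the listed properties of $\Phi_0$.

The expression under the supremum does not change if a constant is added to $b'$, so we may take $b'\in\cH_o$. Let $(x,b)$ range over a compact set. Then $\Phi_0(x,b')$ and $\Phi(x,b)$ are bounded. For $L$ large we can therefore replace $\langle b,b'\rangle$ by $\max\{\langle b,b'\rangle,-L\}$ without changing the supremum. The truncated function is uniformly continuous on compact sets. Thus $\Phi$ is locally the supremum of an equicontinuous family.
\end{proof}

\begin{definition}
Let $\tA$ be the set of vectors $v$ tangent to lines such that
\[
	\Phi(\gamma_v(t),b)=\Phi(\pi v,b)-t\quad\text{for all }t\in\bR,
\]
where $b\in\cH$ has center $v^+$. For $v\in\tA$, let $\tchi(v)$ be the unique vector $w\in T_1\tN$ with $w^\pm=v^\pm$ and $\Phi(\pi v,b_w)=0$.
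\end{definition}

By this definition,
\begin{equation}\label{eq:cal}
	\Phi(\gamma_v(t),b_{\tchi v})=-t\qquad\text{for }v\in\tA,\ t\in\bR .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{semi}]
By Lemma~\ref{potential}, the set $\tA$ is closed and invariant, and $\tchi$ is continuous and equivariant. Equation~\eqref{eq:cal} and $b_{\psi_tw}=b_w+t$ show that $\tchi$ preserves time. The distance bound in (i) follows from the compactness of $\cA$.

Let $v$ be tangent to an axis of $\beta$, in the direction of translation, and let $b$ have center $v^+$. Then $b\circ\beta=b-\ell(\beta)$, and so
\[
	\Phi\big(\gamma_v(t+\ell(\beta)),b\big)=\Phi(\gamma_v(t),b\circ\beta)=\Phi(\gamma_v(t),b)-\ell(\beta)
\]
for all $t$. As $\Phi(\cdot,b)$ is $1$-Lipschitz, $v\in\tA$. Its orbit is mapped onto the orbit tangent to the axis of $\beta$ in $\tN$. This gives the second assertion of (ii). The first follows because periodic points are dense in $T_1N$.

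In the situation of (iii), the function $\Phi(\cdot,b)$ drops by $2$ from $\gamma_v(-1)$ to $\gamma_{v'}(1)$. The broken geodesic through $\pi v$ joining these points is therefore minimizing, and $v=v'$.

For (iv), let $w=\tchi v$ and $w'=\tchi v'$. We may assume that $w^-\ne w'^+$, and we take $y$ as in~\eqref{eq:S}. For $T\ge1$, equation~\eqref{eq:cal} for $v'$ gives
\[
	\Phi(\gamma_v(-T),b_{w'})\le d\big(\gamma_v(-T),\gamma_{v'}(1)\big)-1\le T+h(v,v').
\]
By~\eqref{eq:S}, the left side equals $\Phi(\gamma_v(-T),b_{\psi_{-T}y})+T+S(w,w')$. Now $\Phi(\gamma_v(-T),b_{\psi_{-T}w})=0$, and $d_S(\psi_{-T}y,\psi_{-T}w)\to0$ as $T\to\infty$. By cocompactness, $(x,u)\mapsto\Phi(x,b_u)$ is uniformly continuous on each set $\{d_0(fx,\pi u)\le C\}$. Hence $\Phi(\gamma_v(-T),b_{\psi_{-T}y})\to0$, and (iv) follows.
\end{proof}

\section{The graph of the semi-conjugacy}\label{sec:graph}

So far $\chi$ is only continuous. Its graph
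\[
	G:=\{(v,\chi v)\colon v\in\cA\}\subset T_1M\times T_1N
\]
turns out to be much more regular.

\begin{theorem}\label{graph}
\begin{enumerate}
\item[(i)] The set $G$ is a finite union of bi-Lipschitz images of compact subsets of $\bR^{2n-1}$.
\item[(ii)] For every Borel set $B\subset\cA$,
\[
	m(B)=\int_{T_1N}\#\big(B\cap\chi^{-1}(w)\big)\,dm_0(w).
\]
\item[(iii)] At $m$-almost every $v\in\cA$ the map $\chi$ is differentiable relative to $\cA$, with invertible derivative.
\end{enumerate}
\end{theorem}

We expand both sides of Theorem~\ref{semi}(iv) to second order. The outcome is a monotonicity condition, to which we apply Minty's change of coordinates~\cite{Mi}, as McCann, Pass, and Warren did for optimal transport plans~\cite{MPW}. The relation between $S$ and symplectic area is known, see~\cite{Ha} and~\cite[Lemma B.7]{Li}. We prove the version we need.

By Darboux's theorem, near any point of either unit tangent bundle there are coordinates $(t,z)\in\bR\times\bR^{2k}$, centered at that point, in which the contact form is $dt+\frac12\omega(z,dz)$. Here $\omega$ is the standard symplectic form. The flow is translation in $t$.

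\begin{lemma}\label{expansion}
Let $s=S$ near a point of $T_1\tN$, or let $s=h$ near a point of $\tA$. In Darboux coordinates there is a quadratic form $Q$ of signature $(k,k)$ on $\bR^{2k}$ such that
\[
	s(p,p')=t'-t+\tfrac12\omega(z,z')+Q(z'-z)+o(\lvert z'-z\rvert^2)
\]
as $p=(t,z)$ and $p'=(t',z')$ both tend to $0$.
\end{lemma}

\begin{proof}
In each case there are two foliations with $C^1$ Legendrian leaves and continuous tangent planes, with the following properties. Their tangent planes $L,L'$ at $0$ are transverse Lagrangian subspaces of $\bR^{2k}$. The point $p$ is joined to $p'$ by a path near $0$ made of an arc in a leaf of the first foliation, a flow arc of signed duration $s(p,p')$, and an arc in a leaf of the second.

For $S$ these are $\Wuu$ and $\Wss$, by~\eqref{eq:S}. For $h$ they are the images under $\phi_1$ and $\phi_{-1}$ of the foliation by unit tangent spheres. Indeed, two points of a line are neither conjugate nor cut points of each other. So these foliations are transverse in the contact plane, and the minimizing geodesic from $\gamma_p(-1)$ to $\gamma_{p'}(1)$ depends smoothly on $(p,p')$. It provides the flow arc.

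Integrating the contact form along the path gives
\[
	s(p,p')=t'-t+\int\tfrac12\omega(z,dz).
\]
Fix $\eps>0$. Near $0$ the leaves project to graphs of slope at most $\eps$ over $L$ and $L'$ in the $z$-space. We may thus choose the two arcs, parametrized by $[0,1]$, so that their projections have velocities $a+O(\eps\lvert a\rvert)$ and $a'+O(\eps\lvert a'\rvert)$ for some $a\in L$ and $a'\in L'$. Then $a$ and $a'$ differ from the components of $z'-z$ in $L\oplus L'$ by $O(\eps\lvert z'-z\rvert)$.

The integral of $\frac12\omega(z,dz)$ along the straight segment from $z$ to $z'$ is $\frac12\omega(z,z')$. Its integral around the loop formed by the projected path and the reversed segment is translation invariant, and equals $\frac12\omega(a,a')+O(\eps\lvert z'-z\rvert^2)$. The lemma follows with $Q(a+a'):=\frac12\omega(a,a')$ for $a\in L$ and $a'\in L'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{graph}]
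Fix $v_0\in\tA$. Take Darboux coordinates $(t,z)$ at $v_0$ and $(\tau,\zeta)$ at $\tchi v_0$, on sets small enough to embed in $T_1M$ and $T_1N$. Let $Q_h$ and $Q_S$ be the forms given by Lemma~\ref{expansion}, and put
\begin{gather*}
	\sigma:=t-\tau,\qquad Z:=(z,\zeta),\\
	\Omega(Z,Z'):=\omega(z,z')-\omega(\zeta,\zeta'),\qquad Q(Z):=Q_h(z)-Q_S(\zeta).
\end{gather*}
The form $Q$ has signature $(2k,2k)$. Choose linear coordinates $Z=(Z_+,Z_-)$ with $Q(Z)=\lvert Z_+\rvert^2-\lvert Z_-\rvert^2$, and let $\lvert Z\rvert^2:=\lvert Z_+\rvert^2+\lvert Z_-\rvert^2$. By Theorem~\ref{semi}(iv), any two points of the graph close to $(v_0,\tchi v_0)$ satisfy
\begin{equation}\label{eq:mono}
	\sigma'-\sigma+\tfrac12\Omega(Z,Z')+Q(Z'-Z)\ge-\tfrac12\lvert Z'-Z\rvert^2 .
\end{equation}
Exchanging the two points changes the sign of $\sigma'-\sigma+\frac12\Omega(Z,Z')$ and leaves the other terms unchanged. Therefore
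\begin{gather}
	\lvert Z_-'-Z_-\rvert^2\le3\,\lvert Z_+'-Z_+\rvert^2,\label{eq:lip}\\
	\big\lvert\sigma'-\sigma+\tfrac12\Omega(Z,Z')\big\rvert\le2\,\lvert Z'-Z\rvert^2.\label{eq:leg}
\end{gather}
Since $\Omega(Z,Z')=\Omega(Z,Z'-Z)$, these inequalities show that on the graph all coordinates are Lipschitz functions of $(t,Z_+)\in\bR^{2k+1}$. So a compact neighborhood of our point in $G$ has a bi-Lipschitz parametrization $(F,F_0)$ by a compact set $E\subset\bR^{2k+1}$. On $E$ the map $F$ is injective and $F_0=\chi\circ F$. This proves (i). Extend $F$ and $F_0$, in coordinates, to Lipschitz maps on $\bR^{2k+1}$.

\begin{claim}
At almost every point of $E$ we have $F^*\alpha=F_0^*\alpha_0$ and $F^*d\alpha=F_0^*d\alpha_0$.
\end{claim}

\begin{proof}
Let $e$ be a density point of $E$ at which both maps are differentiable. For every vector $X$, the set $E$ contains points $e+rX+o(r)$ as $r\to0$. So~\eqref{eq:leg} gives $d\sigma+\frac12\Omega(Z,dZ)=0$ at $e$, which is the first identity.

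Next sum~\eqref{eq:leg} over a closed chain of $q$ points of the graph. The terms in $\sigma$ cancel, and the cyclic sum $\sum\Omega(Z_i,Z_{i+1})$ is invariant under translations. Rescaling at $e$ we get
\[
	\Big\lvert\sum_{i\bmod q}\Omega(Y_i,Y_{i+1})\Big\rvert\le4\sum_{i\bmod q}\lvert Y_{i+1}-Y_i\rvert^2
\]
for any vectors $Y_i$ in the image of the derivative of $Z$ at $e$. Given $Y,Y'$ in this image, take $Y_i=\cos(2\pi i/q)Y+\sin(2\pi i/q)Y'$. As $q\to\infty$ the left side tends to $2\pi\lvert\Omega(Y,Y')\rvert$ and the right side to $0$. Thus $\Omega(Y,Y')=0$, which is the second identity.
\end{proof}

By the Claim, the Jacobians of $F$ and $F_0$ with respect to $m$ and $m_0$ agree almost everywhere on $E$. The area formula gives (ii) for $B\subset F(E)$, and the general case follows by additivity.

The area formula also shows that $m$-almost every $v\in\cA$ has the form $F(e)$, in a chart whose image is a neighborhood of $v$ in $\cA$, where $DF(e)$ and $DF_0(e)$ exist and are invertible. If $v'=F(e')\to v$ in $\cA$, then $e'\to e$ because $\chi$ is continuous. Hence $\chi$ has derivative $DF_0(e)DF(e)^{-1}$ at $v$ relative to $\cA$. This is (iii).
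\end{proof}

\begin{corollary}\label{positive}
We have $m(\cA)>0$. For $m_0$-almost every $w$, and for $m$-almost every $v\in\cA$, the fibers $\chi^{-1}(w)$ and $\chi^{-1}(\chi v)$ are finite. Moreover, $\dim\Es(v)=k$ for $m$-almost every $v\in\cA$.
\end{corollary}

\begin{proof}
Take $B=\cA$ in Theorem~\ref{graph}(ii). Since $\chi$ is onto and $m$ is finite, $m(\cA)>0$ and almost every fiber is finite. The same formula shows that preimages of null sets are null.

At a density point $v$ of $\cA$ the relative derivative $L_v$ of $\chi$ is unique, if it exists. So for almost every $v\in\cA$ and all integers $j$,
\[
	D\phi_j\circ L_v^{-1}=L_{\phi_jv}^{-1}\circ D\psi_j .
\]
By Poincar\'e recurrence, $\lVert L_{\phi_jv}^{-1}\rVert$ is bounded along a sequence $j\to\infty$. Hence all nonzero vectors in the image under $L_v^{-1}$ of the stable space of $\chi v$ have negative exponent. This image has dimension $k$, which is the largest possible dimension of $\Es(v)$.
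\end{proof}

\section{Absence of conjugate points}\label{sec:ncp}

We now show that the set of minimizing geodesics constructed above is everything.

\begin{theorem}\label{ncp}
We have $\cA=T_1M$. In particular, $g$ has no conjugate points.
\end{theorem}

Call a compact topological $k$-disc $D\subset\tA$ a \emph{stable disc} if $d_S(\phi_tv,\phi_tv')\to0$ as $t\to\infty$ for all $v,v'\in D$. Since $\tchi$ is uniformly continuous, it maps a stable disc into one leaf of $\Wss$.

\begin{lemma}\label{sweep}
If $D$ is a stable disc, then the map $D\times\bR\to\tM$, $(v,t)\mapsto\gamma_v(t)$, has closed image and sends $(D\setminus\partial D)\times\bR$ onto an open set.
\end{lemma}

\begin{proof}
The map is proper because the geodesics are lines. Suppose that $\gamma_v(t)=\gamma_{v'}(t')$. Theorem~\ref{semi}(iii) gives $\phi_tv=\phi_{t'}v'$. An orbit in $T_1\tN$ meets a leaf of $\Wss$ at most once, so $t=t'$ and $v=v'$. The map is thus injective. As $\dim\tM=k+1$, invariance of domain applies.
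\end{proof}

\begin{lemma}\label{oneleaf}
There is $\xi\in\partial$ such that every point of $\tM$ is the footpoint of a vector $v\in\tA$ with $v^+=\xi$.
\end{lemma}

\begin{proof}
Almost every point of $T_1M$ is forward recurrent. By Corollary~\ref{positive} and Theorem~\ref{pesin}, for almost every $v\in\cA$ the disc $W^{\rm s}_{\rm loc}(v)$ has dimension $k$, and forward recurrent points are dense in it. Such a point belongs to the $\omega$-limit set of $v$, hence to $\cA$. Since $\cA$ is closed, $W^{\rm s}_{\rm loc}(v)\subset\cA$.

We lift these discs to $\tA$. For almost every $v$ the fiber through $v$ is finite. So there is a concentric subdisc $D(v)\subset W^{\rm s}_{\rm loc}(v)$ of rational radius whose boundary misses this fiber. It can be chosen measurably and equivariantly. Then
\[
	\delta(v):=\dist\big(\tchi v,\tchi(\partial D(v))\big)>0 .
\]
By Poincar\'e recurrence there are $v\in\tA$, $\delta>0$, and times $T_i\to\infty$ with $\delta(\phi_{T_i}v)\ge\delta$. Consider the stable discs $D_i:=\phi_{-T_i}D(\phi_{T_i}v)$. Each has $v$ as an interior point.

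\begin{claim}
Given a ball $B\subset\tM$ centered at $\pi v$, for large $i$ no geodesic $\gamma_{v'}$ with $v'\in\partial D_i$ meets $B$.
\end{claim}

\begin{proof}
Otherwise, along a subsequence, there are $v_i\in\partial D_i$ and $t_i\in\bR$ with $\gamma_{v_i}(t_i)\in B$. Put $w=\tchi v$ and $w_i=\tchi v_i\in\Wss(w)$. By Theorem~\ref{semi}(i) the points $\gamma_{w_i}(t_i)$ stay in a bounded set. Since $b_w(\gamma_{w_i}(t_i))=-t_i$, the times $t_i$ are bounded. So the vectors $w_i$ lie in a compact subset of $\Wss(w)$. It follows that $d_S(\psi_{T_i}w_i,\psi_{T_i}w)\to0$. But this distance is at least $\delta$.
\end{proof}

By the Claim and Lemma~\ref{sweep}, for large $i$ the union of the geodesics $\gamma_{v'}$, $v'\in D_i$, meets $B$ in a nonempty set which is open and closed in $B$. So it contains $B$. The lemma follows with $\xi=v^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ncp}]
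The set of points $\xi$ with the property in Lemma~\ref{oneleaf} is nonempty, closed, and $\Gamma$-invariant. Hence it is all of $\partial$. Fix $x\in\tM$ and let $\tA_x$ be the set of vectors of $\tA$ with footpoint $x$. By Theorem~\ref{semi}(iii), the map $v\mapsto v^+$ is a continuous bijection from the compact set $\tA_x$ onto $\partial$. So $\tA_x$ is a topological $k$-sphere inside the unit tangent sphere at $x$, which also has dimension $k$. By invariance of domain the two coincide. Thus $\tA=T_1\tM$, and every geodesic of $\tM$ is a line.
\end{proof}

\section{Strips and Lyapunov exponents}\label{sec:strips}

We are now in the situation of~\cite{GR,MR}: the map $\chi$ is defined on all of $T_1M$, and its fibers are the cross sections of the strips of bi-asymptotic geodesics. For an ergodic invariant probability measure $\mu$ of $\phi_t$, let $\lambda_1(\mu)\ge\dots\ge\lambda_k(\mu)\ge0$ be the upper half of its Lyapunov spectrum. This section is devoted to the following comparison.

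\begin{theorem}\label{exponents}
\begin{enumerate}
\item[(i)] For every ergodic $\mu$ we have $\lambda_k(\mu)>0$.
\item[(ii)] For every ergodic $\mu$ we have $\lambda_1(\mu)+\dots+\lambda_k(\mu)\le\int J(\chi v,1)\,d\mu(v)$.
\item[(iii)] If $\phi_Pv=v$ with $P>0$, then $\big\lVert\bigwedge^kD\phi_P|_{\cC_v}\big\rVert\ge e^{J(\chi v,P)}$.
\end{enumerate}
\end{theorem}

\subsection{Connectedness of strips and divergence of rays}

The connectedness of strips is due to Rifford and Ruggiero~\cite{RR} for quasi-convex coverings in which rays diverge. The argument is short in our setting.

\begin{lemma}\label{connected}
Preimages of connected sets under $\tchi$ and under $\chi$ are connected. Both maps send $m$ to $m_0$.
\end{lemma}

\begin{proof}
Suppose that $\tchi v=\tchi v'$. By Theorem~\ref{semi}(i), $d(\gamma_v(t),\gamma_{v'}(t))\le C$ for all $t$. For $T$ large, let $c_\pm\colon[0,1]\to\tM$ be the geodesic segment from $\gamma_v(\pm T)$ to $\gamma_{v'}(\pm T)$. Let $v_T(u)$ be the velocity at time $T$ of the unit speed geodesic which starts at $c_-(u)$ and passes through $c_+(u)$. As $g$ has no conjugate points, $v_T$ is a continuous path from $v$ to $v'$.

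By Gromov hyperbolicity, the segments from $c_-(u)$ to $c_+(u)$ stay at uniformly bounded distance from $\gamma_v$. So the paths $v_T$ stay in a compact set. A Hausdorff limit of them, as $T\to\infty$, is a connected set $K$ of vectors with endpoints $v^\pm$, and it contains $v$ and $v'$. For $p\in K$ write $\tchi p=\psi_{s(p)}\tchi v$. The continuous map $p\mapsto\phi_{-s(p)}p$ sends $K$ into the fiber and fixes $v$ and $v'$. Hence the fibers of $\tchi$ are connected. So are those of $\chi$, which are their projections.

Both maps are proper surjections, so the first assertion follows. By Corollary~\ref{positive}, almost every fiber is a single point. Theorem~\ref{graph}(ii) now gives $\chi_*m=m_0$, and the statement for $\tchi$ follows by equivariance.
\end{proof}

\begin{lemma}\label{diverge}
Let $v,v'\in T_1\tM$ have the same footpoint and form a sufficiently small angle $\theta$. If $T\ge0$ and $d(\gamma_v(T),\gamma_{v'}(T))\le1$, then $\theta^2\le Ce^{-\lambda T}$.
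\end{lemma}

\begin{proof}
Let $w=\tchi v$ and $w'=\tchi v'$. Let $c_1$ be the geodesic from $w^-$ to $w'^+$, and $c_2$ the one from $w'^-$ to $w^+$. Since $\theta$ is small, $w'$ is close to $w$, and both geodesics pass near $\pi w$. From there they follow $\gamma_{w'}$ and $\gamma_w$, respectively, at bounded distance. So both pass within a bounded distance of $\gamma_w(T)$. By Theorem~\ref{geometry}(iii) there are points $y_i\in c_i$ with $d_0(y_1,y_2)\le Ce^{-\lambda T}$. Using $b_{-w}+b_w\ge0$ and $b_{-w'}+b_{w'}\ge0$ at $y_1$, we get
\[
	S(w,w')+S(w',w)=(b_{-w}+b_{w'})(y_1)+(b_{-w'}+b_w)(y_2)\ge-2d_0(y_1,y_2).
\]
On the other hand, the curvature of $g$ is bounded below, so Toponogov's theorem shows that $h(v,v')$ and $h(v',v)$ are at most $-c\theta^2$. Apply Theorem~\ref{semi}(iv).
\end{proof}

\subsection{Lyapunov charts}

Let $\exp_v$ be the exponential map of the Sasaki metric on $T_1\tM$. Fix a small $r_*>0$ and consider the cross sections
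\[
	\Sigma_v:=\exp_v\{z\in\cC_v\colon\lvert z\rvert\le r_*\}.
\]
Since all geodesics are lines, an orbit in $T_1\tM$ meets $\Sigma_v$ at most once. Let $P_v$ be the Poincar\'e map from $\cC_v$ to $\cC_{\phi_1v}$ in these coordinates. It is defined on a ball of uniform size, is uniformly $C^2$, and satisfies $P_v(0)=0$ and $DP_v(0)=D\phi_1|_{\cC_v}$.

Let $\mu$ be ergodic. Write $\cC_v=\Eu\oplus\Ecs$ for the sums of the Oseledets spaces with positive and with nonpositive exponents. We recall the Oseledets--Pesin reduction, see~\cite[Supplement]{KH} and~\cite[Appendix]{LY}. Given $\eps,\delta>0$, for $\mu$-almost every $v$ there are an inner product on $\cC_v$ making the Oseledets spaces orthogonal and a radius $r(v)\in(0,r_*)$. Both are measurable in $v$. The norm $\lVert z\rVert:=\max\{\lVert z^{\rm u}\rVert,\lVert z^{\rm cs}\rVert\}$ defined by this inner product satisfies $\lVert z\rVert\ge\lvert z\rvert$, and:
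\begin{itemize}
\item on the Oseledets space of exponent $\kappa$, the map $D\phi_1$ multiplies norms by factors in $[e^{\kappa-\eps},e^{\kappa+\eps}]$;
\item $e^{-\eps}\le r(\phi_1v)/r(v)\le e^\eps$;
\item $\lVert DP_v(z)-DP_v(0)\rVert\le\delta$ whenever $\lVert z\rVert\le r(v)$.
\end{itemize}
We always take $\eps$ small compared with the positive exponents of $\mu$, and $\delta$ small compared with $\eps$. Along the orbit of a lifted typical vector $v$ we write $r_j:=r(\phi_jv)$. For $z\in\cC_v$, we denote by $z_j\in\cC_{\phi_jv}$ its successive images under the Poincar\'e maps.

\begin{lemma}\label{hyperbolic}
No ergodic measure $\mu$ has a zero exponent.
\end{lemma}

\begin{proof}
Suppose the contrary, so that $\dim\Ecs>k$. Take $\eps<\lambda/6$ and a typical $v$. Cut off the nonlinear part of each $P_{\phi_jv}$ outside the ball of radius $r_j/2$. The Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH} gives a $C^1$ graph $W\subset\cC_v$, tangent to $\Ecs$ at $0$, on which the modified maps satisfy $\lVert z_j\rVert\le Ce^{2\eps j}\lVert z\rVert$. If $\Eu=0$ we simply take $W=\cC_v$. Since $r_j\ge r_0e^{-\eps j}$, for small $z\in W\setminus\{0\}$ the modified orbit is a true orbit up to an integer time
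\[
	T\ge\frac{1}{3\eps}\log\frac1{\lvert z\rvert}-C,
\]
where $C$ may depend on $v$ and $\eps$ but not on $z$.

Let $V\subset\cC_v$ be the vertical subspace. It is Lagrangian, and $\exp_v(V)$ is the unit tangent sphere at $\pi v$. On a closed manifold without conjugate points, a nonzero Jacobi field vanishing at time $0$ is unbounded in positive time \cite[Proposition 2.9]{Eb}. Hence $V\cap\Es=0$. As $\Es$ is the symplectic orthogonal of $\Ecs$, we get $V+\Ecs=\cC_v$. So $W$ and $V$ meet transversally at $0$ in a manifold of positive dimension.

Take a small $z\ne0$ in $W\cap V$ and let $v'=\exp_vz$. It forms the angle $\theta=\lvert z\rvert$ with $v$. Its orbit crosses $\Sigma_{\phi_Tv}$ at some time $T'$. Both geodesics minimize from $\pi v$, so $\lvert T'-T\rvert\le r_*$, and thus $d(\gamma_v(T),\gamma_{v'}(T))\le 2r_*\le1$. Lemma~\ref{diverge} gives $\theta^2\le C\theta^{\lambda/(3\eps)}$. This fails as $\theta\to0$.
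\end{proof}

\begin{lemma}\label{trivial}
Let $\mu$ be ergodic. Then $\tchi^{-1}(\tchi v)=\{v\}$ for every lift $v$ of $\mu$-almost every vector.
\end{lemma}

\begin{proof}
By Lemma~\ref{hyperbolic} and Theorem~\ref{pesin}(i), there are small $k$-discs $D^{\rm s}$ and $D^{\rm u}$ around $v$ in its local stable and unstable manifolds, with $D^{\rm s}\cap D^{\rm u}=\{v\}$. Let $v'$ be a point of the fiber close to $v$. By Lemma~\ref{sweep}, $\pi v'=\gamma_p(t)$ for some $p\in D^{\rm s}$ and $t\in\bR$. Theorem~\ref{semi}(iii) gives $v'=\phi_tp$. Then $\psi_{-t}\tchi v=\tchi p\in\Wss(\tchi v)$, so $t=0$ and $v'\in D^{\rm s}$.

Applying the same two results to the stable disc $-D^{\rm u}$, we get $v'=\phi_tp$ with $p\in D^{\rm u}$. Now $\tchi p\in\Wuu(\tchi v)$, so again $t=0$. Hence $v'=v$. Thus $v$ is isolated in its fiber, which is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exponents}]
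Item (i) is Lemma~\ref{hyperbolic}. In particular $\Ecs=\Es$, and we write $z=(z^{\rm u},z^{\rm s})$.

For (ii), let $\kappa:=\lambda_k(\mu)$ and $\lambda^+:=\lambda_1(\mu)+\dots+\lambda_k(\mu)$. For typical $v$ and an integer $T\ge1$, consider the compact set
\[
	R_T:=\{z\in\cC_v\colon\lVert z_j\rVert\le r_j\text{ for }0\le j\le T\}.
\]

\begin{claim}
The set $R_T$ has volume at most $C(v)e^{-(\lambda^+-2k\eps)T}$. If $z\in R_T$ and $0<j<T$, then $\lVert z_j\rVert<r_j$.
\end{claim}

\begin{proof}
The cone $\{\lVert z^{\rm s}\rVert\le\lVert z^{\rm u}\rVert\}$ is preserved and expanded by the Poincar\'e maps, both for tangent vectors and for differences of points in the charts. So $z^{\rm u}\mapsto z_T^{\rm u}$ is injective on each slice of $R_T$ on which $z^{\rm s}$ is constant. Its Jacobian is at least $\big((1-\delta)^ke^{\lambda^+-k\eps}\big)^T$, and its image lies in a ball of radius $r_*$. Fubini's theorem gives the volume bound. For $0<j<T$ we have
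\[
	\lVert z_j^{\rm u}\rVert\le e^{\eps-\kappa}(r_{j+1}+\delta r_j)<r_j,\qquad
	\lVert z_j^{\rm s}\rVert\le(e^{\eps-\kappa}+\delta)\,r_{j-1}<r_j. \qedhere
\]
\end{proof}

Let $U(v):=\{\phi_s\exp_vz\colon z\in\cC_v,\ \lVert z\rVert<r(v),\ \lvert s\rvert<r_*\}$. Since $\tchi$ is proper, Lemma~\ref{trivial} gives a radius $\rho(v)>0$ such that the preimage of the closed $\rho(v)$-ball around $\tchi v$ lies in $U(v)$. We can take $\rho$ measurable, because the diameter of the preimage of a closed ball is upper semicontinuous in its center. By Poincar\'e recurrence, for typical $v$ there are a small $\rho>0$ and arbitrarily large integers $T$ with $\rho(v)\ge\rho$ and $\rho(\phi_Tv)\ge\rho$. For such $T$ let
\[
	X:=\tchi^{-1}\big(Y_T(\tchi v,\rho)\big).
\]
By Lemma~\ref{connected} this set is connected. It satisfies $X\subset U(v)$ and $\phi_TX\subset U(\phi_Tv)$.

Let $X'\subset\cC_v$ be the projection of $X$ along the flow. It is connected and contains $0$. If $z\in X'\cap R_T$, then $\lVert z\rVert<r_0$. Also $\lVert z_T\rVert<r_T$, since the corresponding orbit meets $U(\phi_Tv)$ and crosses $\Sigma_{\phi_Tv}$ only once. By the Claim, $z$ is an interior point of $R_T$. So $X'\cap R_T$ is open and closed in $X'$, and $X'\subset R_T$. By Theorem~\ref{dynamics}(ii) and Lemma~\ref{connected},
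\[
	c(\rho)\,e^{-J(\chi v,T)}\le m_0\big(Y_T(\tchi v,\rho)\big)=m(X)\le C(v)\,e^{-(\lambda^+-2k\eps)T}.
\]
Let $T\to\infty$ and apply Birkhoff's theorem. Since $\eps$ is arbitrary, (ii) follows.

In (iii), the closed orbit of $v$ is hyperbolic by (i). Let $\Delta$ be the Jacobian of $D\phi_P$ on its unstable space. Fix a small $r>0$. For $r'$ small enough, $\chi$ maps the Bowen ball of $\phi_t$ of center $v$, radius $r'$, and length $jP$ into $B_{jP}(\chi v,r)$, for all $j\ge1$. Theorem~\ref{dynamics}(ii) and $\chi_*m=m_0$ give $c\,\Delta^{-j}\le Ce^{-jJ(\chi v,P)}$. Hence $\Delta\ge e^{J(\chi v,P)}$, which implies (iii).
\end{proof}

\section{Uniform hyperbolicity and rigidity}\label{sec:uniform}

That all invariant measures are hyperbolic does not exclude tangencies between stable and unstable directions. We rule these out with periodic orbits, in the spirit of Kalinin's periodic approximation of exponents~\cite{Kal}. No closing lemma for $\phi_t$ is available at this point, and the finite area of the graph $G$ serves as a substitute.

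\subsection{Short periodic orbits}

\begin{proposition}\label{periodic}
Every ball of radius $\rho\le1/2$ in $T_1M$ contains a periodic point of $\phi_t$ of period at most $C\lvert\log\rho\rvert$.
\end{proposition}

\begin{proof}
Let $v$ be the center of the ball, let $q:=2n-1$, and let $Z_s:=\{v'\colon d_S(v,v')=s\}$. By Theorem~\ref{graph}(i), for each $r\le1$ we can cover $T_1M$ by at most $Cr^{-q}$ sets which, together with their images under $\chi$, have diameter at most $r$. Each of them meets $Z_s$ only for $s$ in an interval of length $r$. So there is $s\in[\rho/2,\rho]$ for which at most $Cr^{1-q}/\rho$ of them meet $Z_s$. The $r$-neighborhood of $\chi(Z_s)$ then has measure at most $Cr/\rho$.

On the other hand, Lemma~\ref{connected} gives
\[
	m_0\big(\chi(B(v,\rho/2))\big)\ge m\big(B(v,\rho/2)\big)\ge c\rho^q.
\]
Take $r=c'\rho^{q+1}$, where $c'$ is a small constant. Then the open ball $B(v,\rho/2)$ contains a point $v'$ such that $B(\chi v',r)$ is disjoint from $\chi(Z_s)$. The preimage of $B(\chi v',r)$ is connected, contains $v'$, and misses $Z_s$. So it lies in $B(v,\rho)$. By Theorem~\ref{dynamics}(i) and Theorem~\ref{semi}(ii), it contains a periodic point of period at most $C\lvert\log r\rvert$.
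\end{proof}

\subsection{The Anosov property}

We use two general results. The first is the semi-uniform subadditive ergodic theorem~\cite{Sc,SS}. Its version for flows follows from the version for the time-one map, by averaging measures along the flow.

\begin{theorem}\label{semiuniform}
Let $(a_T)_{T\ge0}$ be a continuous subadditive cocycle over a continuous flow on a compact metric space. If $\lim_{T\to\infty}\frac1T\int a_T\,d\mu<\kappa$ for every ergodic $\mu$, then there are $\kappa'<\kappa$ and $C$ such that $a_T\le\kappa'T+C$ everywhere.
\end{theorem}

\begin{theorem}[{Bochi and Gourmelon~\cite[Theorem A]{BG}}]\label{domination}
A continuous invertible linear cocycle over a homeomorphism of a compact space has a dominated splitting of index $k$ if, and only if, the ratio $\sigma_{k+1}/\sigma_k$ of the singular values of its iterates decays exponentially and uniformly.
\end{theorem}

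\begin{proof}[Proof of Theorem~\ref{main}]
Let $A_T(v):=D\phi_T|_{\cC_v}$, and let $\sigma_1\ge\dots\ge\sigma_{2k}$ be its singular values for the Sasaki metric. As $A_T$ is symplectic, $\sigma_{k+1}=1/\sigma_k$. Apply Theorem~\ref{semiuniform} to the cocycles $\log\lVert\bigwedge^iA_T(v)\rVert-J(\chi v,T)$ with $i=k-1$ and $i=k$. By Theorem~\ref{exponents}(i) and (ii), there is $a>0$ such that, for every $\eps>0$, all $v$, and all $T\ge0$,
\begin{align}
	\big\lVert{\textstyle\bigwedge^{k-1}}A_T(v)\big\rVert&\le C\,e^{J(\chi v,T)-aT},\label{eq:k-1}\\
	\big\lVert{\textstyle\bigwedge^{k}}A_T(v)\big\rVert&\le C_\eps\,e^{J(\chi v,T)+\eps T}.\label{eq:k}
\end{align}
If $k=1$, the left side of~\eqref{eq:k-1} is $1$.

Since the flow is smooth, there is $L\ge1$ such that $v\mapsto\sigma_k(A_T(v))$ is $e^{LT}$-Lipschitz for all $T\ge1$. Given $v$ and $T\ge1$, Proposition~\ref{periodic} provides a periodic point $p$ with $d_S(v,p)\le e^{-LT}$. Passing to a multiple if necessary, it has a period $P\in[T,KT]$, where $K$ does not depend on $v$ or $T$. By Theorem~\ref{exponents}(iii), and by~\eqref{eq:k} at $\phi_Tp$,
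\[
	e^{J(\chi p,P)}\le\big\lVert{\textstyle\bigwedge^k}A_P(p)\big\rVert
	\le\big\lVert{\textstyle\bigwedge^k}A_T(p)\big\rVert\cdot C_\eps\,e^{J(\chi p,P)-J(\chi p,T)+\eps KT}.
\]
Choose $\eps=a/(2K)$. Together with~\eqref{eq:k-1} this yields
\[
	\sigma_k(A_T(p))=\frac{\lVert\bigwedge^kA_T(p)\rVert}{\lVert\bigwedge^{k-1}A_T(p)\rVert}\ge c\,e^{aT/2}.
\]
Therefore $\sigma_k(A_T(v))\ge c\,e^{aT/2}-1$ for all $v\in T_1M$ and all $T\ge1$.

By Theorem~\ref{domination}, $D\phi_1$ has a continuous dominated splitting $\cC=E\oplus E'$ into bundles of rank $k$. For large $T$, the conorm of $A_T$ on $E$ and its norm on $E'$ are comparable to $\sigma_k$ and $\sigma_{k+1}$, respectively. So $E$ is uniformly expanded and $E'$ is uniformly contracted. These properties characterize the two bundles, so they are invariant under every $\phi_t$. Thus $g$ is Anosov.

Theorem~\ref{geometry}(i) now applies to $g$, so geodesics of $\tM$ are determined by their endpoints. Hence $\chi$ is injective, and it is a time-preserving conjugacy. By Lemma~\ref{connected} it sends $m$ to $m_0$. Comparing total masses gives the equality of volumes.
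\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem~\ref{rigidity}]
By Theorem~\ref{main}, $g$ is Anosov and has the same volume as $g_0$.

By~\cite[Theorem 1.1]{GLP}, two Anosov metrics on a closed oriented surface with the same marked length spectrum are isometric by a map isotopic to the identity. This proves (i) if $N$ is orientable. Otherwise we apply it to the orientable double cover, and lift to get an isometry $I\colon(\tN,g)\to(\tN,g_0)$ at bounded distance from the identity. For $\beta\in\pi_1(N)$, the map $\beta^{-1}I\beta I^{-1}$ is an isometry of $g_0$ which fixes $\partial$ pointwise. It preserves every geodesic, so it is the identity. Thus $I$ descends to $N$.

For (ii) we follow~\cite{Ka}. Write $g=u^2g_0$ with $u>0$. The average of $u$ along every closed geodesic of $g_0$ is at least $1$. Measures on closed orbits of an Anosov geodesic flow are dense among its invariant probability measures~\cite{Si}. So the average of $u$ over $(N,g_0)$ is at least $1$. The average of $u^n$ equals $1$, because the volumes agree. By the equality case of Jensen's inequality, $u\equiv1$.
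\end{proof}

\begin{proof}[Proof of Theorem~\ref{conjugacy}]
Let the conjugacy be a homeomorphism $T_1M\to T_1N$, where $(N,g_0)$ is Anosov. Then $M$ and $N$ have the same dimension $n$. If $n\ge3$, the footpoint projections induce isomorphisms of fundamental groups. If $n=2$, then $\pi_1(T_1M)$ has exponential growth, so $M$ has negative Euler characteristic. For both surfaces the fiber then generates the largest cyclic normal subgroup of the fundamental group of the unit tangent bundle.

In either case the conjugacy induces an isomorphism $\pi_1(M)\to\pi_1(N)$. It matches the closed geodesics in corresponding free homotopy classes and preserves their lengths. So the marked length spectra agree, and Theorem~\ref{main} applies.
\end{proof}

\section*{Notations}

\begin{center}
\begin{tabular}{lll}
 & arbitrary metric & Anosov model\\[2pt]
manifold, distance & $(M,g)$, $d$ & $(N,g_0)$, $d_0$\\
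geodesic flow & $\phi_t$ & $\psi_t$\\
contact form, Liouville measure & $\alpha$, $m$ & $\alpha_0$, $m_0$\\
cost of changing geodesics & $h(v,v')$ & $S(w,w')$\\
functions attached to $\partial$ & $\Phi(\cdot,b)$ & $b\in\cH$\\
domain and range of $\chi$ & $\cA\subset T_1M$ & $T_1N$
\end{tabular}
\end{center}

\end{document}
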